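\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\Kill}{\mathfrak{k}}
\newcommand{\Len}{\mathfrak{L}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\begin{document}

\title{Equidistribution of Geodesic Nets for Every Riemannian Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a closed Riemannian manifold of dimension at least two, every stationary $1$-varifold of mass one is a weak limit of normalised geodesic nets. The nets are connected, embedded, of multiplicity one, and contain no closed geodesic. In particular, every metric carries infinitely many geodesic nets, as conjectured by Liokumovich and Staffa, and a sequence of them equidistributes. Density and equidistribution were previously known for generic metrics. We also show that geodesic nets with integer multiplicities are dense in every complete manifold of finite volume.
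\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General Framework}

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold, with $n\geq 2$. There are two variational theories for the length $\Len$ on $M$. The first one works with parametrised loops and produces closed geodesics (\cite{Bir}, \cite{LF}). The viscosity method of Michelat and Rivière \cite{MR}, in which the length is penalised by the curvature, is of this kind. The second one works with $1$-cycles and produces geodesic nets (\cite{Alm}, \cite{Pit}, \cite{AA}). Both theories give one critical point for every metric. It is much harder to say how many there are and where they lie, because the multiples of a single critical point are again critical.

A \emph{geodesic net} is a finite non-empty union $\Gamma$ of geodesic segments, meeting only at their endpoints, such that at each endpoint the unit vectors pointing along the segments add up to zero. If the segments carry positive integer weights and the weighted sums vanish, we speak of a net \emph{with multiplicities}. Unless we say so, our nets have no multiplicities.

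A \emph{varifold} will be a finite positive measure $V$ on the unit tangent bundle $SM$ which is invariant under $v\mapsto -v$. It is \emph{stationary} if
\[
\int_{SM}\scal{\nabla_vX}{v}\,dV(v)=0
\]
for every smooth vector field $X$. A union of segments $\Gamma$ defines a varifold $|\Gamma|$ of mass $\Len(\Gamma)$, by integration of even functions along its unit tangent vectors. The varifold of a net is stationary. So is the Liouville measure, and so is any weak limit of stationary varifolds.

\subsection{Construction of Geodesic Nets}

For minimal hypersurfaces in dimensions $3$ to $7$, Song \cite{Song} proved that every metric has infinitely many of them. Density and equidistribution hold for generic metrics, by Irie--Marques--Neves \cite{IMN} and Marques--Neves--Song \cite{MNS}.

For curves, Irie \cite{Iri} proved generic density of closed geodesics on surfaces. Liokumovich and Staffa \cite{LS} proved generic density of nets with multiplicities in all dimensions. Generic equidistribution is due to Li and Staffa \cite{LiS} for $n\leq3$ and to Staffa \cite{Sta} in general. These proofs differentiate min-max values with respect to the metric, so they say nothing about a given metric. Liokumovich and Staffa conjectured that \emph{every} metric has infinitely many nets. This follows in the cases where infinitely many closed geodesics are known to exist, which now include spheres and three-manifolds \cite{OAI} and the other simply connected compact symmetric spaces of rank one \cite{CDZ}.

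A related problem is to find, for every metric, a net which is not a union of closed geodesics. We refer to Hass--Morgan \cite{HM} and Nabutovsky--Parsch \cite{NP}, and to Talipov \cite{Tal} for generic metrics in dimension $n\geq 3$.

Our main result answers all these questions for every metric. It says that stationarity is the only constraint on the asymptotic distribution of nets.

\begin{theorem}\label{main}
Let $(M^n,g)$ be a smooth closed connected Riemannian manifold, $n\geq2$, and let $V$ be a stationary varifold of mass one. There is a sequence of connected geodesic nets $\Gamma_j$, none of which contains a closed geodesic, such that
\[
\Len(\Gamma_j)\longrightarrow\infty\qquad\text{and}\qquad \frac{|\Gamma_j|}{\Len(\Gamma_j)}\rightharpoonup V .
\]
\end{theorem}
\begin{proof}
This follows from Theorems \ref{weighted}, \ref{nondeg} and \ref{multone}, which are put together in Section \ref{limiting}.
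\end{proof}

Taking for $V$ the normalised Liouville measure, we obtain the following.

\begin{cor}\label{equi}
Every closed Riemannian manifold of dimension $n\geq 2$ contains infinitely many distinct connected geodesic nets which contain no closed geodesic. If $M$ is connected, they can be chosen so that, for every $f\in C^0(M)$,
\[
\frac{1}{\Len(\Gamma_j)}\int_{\Gamma_j}f\,ds\longrightarrow\frac{1}{\mathrm{vol}(M)}\int_Mf\,d\mathrm{vol}_g .
\]
Their tangent lines equidistribute as well.
\end{cor}

The method also applies to non-compact manifolds. Whether finite volume forces the existence of a closed geodesic is a question going back to Bangert (see \cite{Ban} for surfaces). Chambers, Liokumovich, Nabutovsky and Rotman \cite{CLNR} constructed a net under a local convexity assumption on the ends. For nets, finite volume alone is enough.

\begin{theorem}\label{finitevol}
In every smooth complete connected Riemannian manifold of finite volume and of dimension $n\geq2$, the union of the geodesic nets with multiplicities is dense.
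\end{theorem}

The proof of Theorem \ref{main} does not use min-max values. It has three parts.

Firstly, we allow positive \emph{real} weights. The balancing condition is then linear in the weights, and convex duality shows that weighted nets approximate $V$. The duality between stresses and expansive motions comes from the theory of tensegrities, see Roth--Whiteley \cite{RW}, and \cite{BMMS} for webs under tension in Euclidean space.

Secondly, real weights can be perturbed freely only if the second variation is non-degenerate, and we are not allowed to change the metric. We attach light vertices instead. We show that a Jacobi field which survives all such attachments extends to a vector field preserving both angles and geodesics, which is then a Killing field.

Thirdly, we replace each vertex by a cluster of $k^2$ vertices, and each weighted edge by a bipartite graph of the corresponding density. A few more edges, arranged in a specific pattern, separate the vertices of each cluster at the two scales $k^{-2}$ and $k^{-4}$. This prevents the edges from overlapping.

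The valence of our nets is unbounded, and we make no claim about the existence of infinitely many closed geodesics. In fact, the equidistribution of tangent lines is false for closed geodesics, as we recall in Section \ref{counter}.

\section{Analytic and Geometric Preliminaries}

Until Section \ref{noncompact}, $M$ is closed. For distinct nearby points $x,y$, let $u(x,y)\in T_xM$ be the unit vector pointing to $y$. The gradient of $d(\cdot,y)$ at $x$ is $-u(x,y)$, and we write $h_{xy}$ for its Hessian. If $x$ and $y$ move with velocities $\xi$ and $\zeta$, the covariant derivative of $u(x,y)$ is
\begin{equation}\label{udot}
\dot u(x,y)=-h_{xy}\xi-B_{xy}\zeta=J'(0)^\perp .
\end{equation}
Here $B_{xy}:T_yM\to T_xM$ is linear, and $J$ is the Jacobi field with boundary values $\xi,\zeta$ along the unit speed segment from $x$ to $y$. We have
\begin{equation}\label{hess}
h_{xy}=d(x,y)^{-1}(\mathrm{Id}-u\otimes u)+O(d(x,y)),\qquad u=u(x,y).
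\end{equation}
Fix $r>0$ with $4r<\mathrm{inj}(M)$, so small that for $0<d(x,y)<r$ the form $h_{xy}$ is positive definite on $u(x,y)^\perp$. In this range, $\ker h_{xy}=\R u(x,y)$ and $\ker B_{xy}=\R u(y,x)$.

We also fix a countable dense set $\D\subset M$, no three points of which lie on a geodesic segment of length at most $2r$. It is built one point at a time, by avoiding finitely many segments.

Let $P\subset M$ be finite. Its set of \emph{edges} $E(P)$ consists of the pairs $e=xy$ with $0<d(x,y)<r$, identified with the corresponding segments. Let $T_P=\bigoplus_{x\in P}T_xM$. The length $\ell_e$ is a smooth function of the positions of the vertices, and for $X\in T_P$,
\[
d\ell_e(X)=-\scal{X(x)}{u(x,y)}-\scal{X(y)}{u(y,x)} .
\]

\begin{defi}
A system of weights $w\in\R^{E(P)}$ is \emph{balanced} at $x$ if $\sum_yw_{xy}u(x,y)=0$. It is a \emph{stress} if it is balanced at every $x\in P$, that is, if $\sum_e w_e\,d\ell_e=0$. It is \emph{positive} if $w_e>0$ for all $e$. For $w\geq0$ we set $V_w=\sum_ew_e|e|$.
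\end{defi}

A stress on $P$ extends by zero to any larger set. The Hessian $Q_w$ of $\sum w_e\ell_e$ will be seen both as a quadratic form and as a symmetric operator on $T_P$:
\begin{equation}\label{Q}
(Q_wX)(x)=-\sum_yw_{xy}\dot u(x,y)=A_xX(x)+\sum_yw_{xy}B_{xy}X(y),\qquad A_x=\sum_yw_{xy}h_{xy}.
\end{equation}
Let $\Kill$ be the finite-dimensional space of Killing fields of $M$. They annihilate $d\ell_e$ for all positions of the vertices. Hence $\Kill|_P\subset\ker Q_w$ for every stress $w$.

\begin{defi}
A finite set $C$ \emph{surrounds} $M$ if it is $r/3$-dense and if for every $y\in M$, as $x$ ranges over the points of $C$ with $0<d(x,y)<r$,
\begin{itemize}
\item[(a)] the vectors $u(y,x)$ span $T_yM$ as a convex cone;
\item[(b)] the pairs $(u(y,x),h_{yx})$ span the vector space $T_yM\oplus\mathrm{Sym}(T_yM)$.
\end{itemize}
\end{defi}

If $P$ contains such a set, the graph $(P,E(P))$ is connected.

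\begin{lemma}\label{surround}
Every dense subset of $M$ contains a finite set $C$ which surrounds $M$. For such a set there is a constant $c_0$ with the following property. If $P\supset C$, $b\geq 0$ and $X\in T_P$ satisfies $d\ell_e(X)\geq-b$ for all $e\in E(P)$, then
\begin{equation}\label{apriori}
\max_P|X|\leq c_0\big(b+\max_C|X|\big).
\end{equation}
\end{lemma}
\begin{proof}
Fix $y$. Suppose that $(\xi,T)$ is orthogonal to $(u(y,x),h_{yx})$ for all $x$ near $y$. By \eqref{hess}, $T(v,v)=\mathrm{tr}\,T$ for every unit vector $v$. As $n\geq2$, this gives $T=0$, and then $\xi=0$. So (a) and (b) hold at $y$ for a finite subset of the given dense set. They are open conditions on $y$, and the first claim follows by compactness.

By (a) and compactness of $SM$, there is $c_0$ such that $|\xi|\leq c_0\max_x\scal{\xi}{u(y,x)}$ for all $y$ and $\xi\in T_yM$, with $x$ as in (a). Since $\scal{X(y)}{u(y,x)}\leq b+|X(x)|$, we get \eqref{apriori}.
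\end{proof}

In particular, a Killing field which vanishes on $C$ is zero. We will identify $\Kill$ with $\Kill|_P$ when $P\supset C$.

\section{First Variation of Length}

Let $P_1\subset P_2\subset\cdots$ be finite sets with dense union. We extend any $X_j\in T_{P_j}$ to a Borel vector field $\widetilde X_j$ on $M$, by parallel transport from a nearest point of $P_j$.

\begin{lemma}\label{weak}
Let $f\in C^0(SM)$ be even. Suppose that the $X_j\in T_{P_j}$ are uniformly bounded and that
\begin{equation}\label{ineq}
d\ell_e(X_j)\geq-\int_ef\qquad\text{for all }e\in E(P_j).
\end{equation}
Then any weak-$*$ limit $X\in L^\infty$ of a subsequence of $\widetilde X_j$ satisfies $\scal{\nabla_vX}{v}\geq-f(v)$ in the sense of distributions on $SM$. If $f=0$, then $X\in\Kill$.
\end{lemma}
\begin{proof}
Let $\varphi_t$ be the geodesic flow, and set $a_j(v)=\scal{\widetilde X_j}{v}$ and $a(v)=\scal Xv$. Fix $0<t<r$. We apply \eqref{ineq} to the points of $P_j$ nearest to the base points of $v$ and $\varphi_tv$. Uniformly in $v$, this gives
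\[
a_j(\varphi_tv)-a_j(v)\geq-\int_0^tf(\varphi_sv)\,ds-o(1).
\]
So the same inequality holds almost everywhere for $a$, with no error term. We divide by $t$ and let $t\to0$.

If $f=0$, the distribution $\scal{\nabla_vX}{v}$ is non-negative. Its integral is zero, as the Liouville measure is invariant, so it vanishes. Thus $X$ solves the Killing equation, and it is smooth by elliptic regularity.
\end{proof}

\begin{defi}
A \emph{core} is a finite set $P$ which surrounds $M$, and such that every $X\in T_P$ with $d\ell_e(X)\geq0$ for all $e\in E(P)$ belongs to $\Kill$.
\end{defi}

\begin{prop}\label{core}
Every dense subset of $M$ contains a core. If $P$ is a core, then:
\begin{itemize}
\item[1)] every finite set containing $P$ is a core;
\item[2)] $P$ carries a positive stress;
\item[3)] if $N$ is a finite set disjoint from $P$, any weights on the edges of $P\cup N$ meeting $N$ which are balanced at the points of $N$ can be completed to a stress, by weights on $E(P)$.
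\end{itemize}
\end{prop}
\begin{proof}
Choose the $P_j$ in the given dense set, with $C=P_1$ surrounding $M$, and suppose that none of them is a core. After subtracting Killing fields and rescaling, we get $X_j\in T_{P_j}$ with $d\ell_e(X_j)\geq0$ and
\[
\max_{P_j}|X_j|=\min_{K\in\Kill}\max_{P_j}|X_j-K|=1 .
\]
By Lemma \ref{weak}, a subsequence of $\widetilde X_j$ converges weakly to some $K\in\Kill$. Set $Z_j=X_j-K$. Then $d\ell_e(Z_j)\geq0$ and $\widetilde Z_j\rightharpoonup0$.

Let $x\in C$, and let $O$ be a small ball whose closure lies in $\{0<d(x,\cdot)<r\}$. Uniformly for $y\in O$,
\[
\scal{Z_j(x)}{u(x,y)}+\scal{\widetilde Z_j(y)}{u(y,x)}\leq o(1).
\]
Integrating over $O$, we see that every limit point $\zeta$ of $Z_j(x)$ satisfies $\scal{\zeta}{\int_Ou(x,y)\,dy}\leq0$. Since $O$ is arbitrary, $\zeta=0$. By \eqref{apriori}, $\max_{P_j}|Z_j|\to0$, which contradicts the normalisation.

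To prove 1), subtract the Killing field which agrees with $X$ on $P$ and use \eqref{apriori}. For 2), the image of $d\ell:T_P\to\R^{E(P)}$ meets the non-negative orthant only at $0$. By Stiemke's theorem of the alternative, it is orthogonal to a vector with positive entries. For 3), the differential of the given weighted length is a linear form on $T_P$ which vanishes on $\Kill=\ker d\ell$. It is therefore a combination of the $d\ell_e$, $e\in E(P)$.
\end{proof}

\begin{theorem}\label{weighted}
Every stationary varifold $V$ is a weak limit of varifolds $V_w$, where $w$ is a non-negative stress on a finite subset of $\D$.
\end{theorem}
\begin{proof}
These varifolds form a convex cone. By the Hahn--Banach theorem, it is enough to prove that if $f\in C^0(SM)$ is even and $\int f\,dV_w\geq0$ for all such $w$, then $\int f\,dV\geq0$.

\textbf{Step 1}: construction of a multiplier.

Let the $P_j$ exhaust $\D$, with $P_1$ a core. By Farkas' lemma, there is $X_j\in T_{P_j}$ satisfying \eqref{ineq}. On $T_{P_1}/\Kill$, the function $X\mapsto\max_e(-d\ell_e(X))$ is continuous, positively homogeneous and positive away from $0$. So after subtracting Killing fields, the $X_j$ are bounded on $P_1$. By \eqref{apriori} they are uniformly bounded. Lemma \ref{weak} gives a bounded $1$-form $\omega$ such that
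\begin{equation}\label{multiplier}
(\nabla_v\omega)(v)\geq-F(v),\qquad F(v)=|v|^2f(v/|v|),
\end{equation}
in the sense of distributions on $TM\setminus0$.

\textbf{Step 2}: regularisation.

We average in the manner of de Rham and of Greene--Wu \cite{GW}. Let $\delta>0$. If $\Phi$ is a diffeomorphism of $M$, then $\Phi^*\omega$ satisfies \eqref{multiplier} with $\Phi^*\nabla$ in place of $\nabla$, and with $F\circ d\Phi$ in place of $F$. The tensor $\Phi^*\nabla-\nabla$ tends uniformly to zero as $\Phi$ tends to the identity in $C^2$. As $\omega$ is bounded and $F$ is continuous, we get for $\Phi$ close to the identity
\begin{equation}\label{pulled}
(\nabla_v\Phi^*\omega)(v)\geq-F(v)-\delta|v|^2 .
\end{equation}
Choose vector fields $Z_1,\dots,Z_l$ spanning $TM$, and set $\Phi_s(x)=\exp_x(\sum s_iZ_i(x))$ for small $s\in\R^l$. The maps $s\mapsto\Phi_s(x)$ are submersions. Hence the average $\omega_\delta$ of $\Phi_s^*\omega$ against a smooth probability density supported near $s=0$ is smooth. It satisfies \eqref{pulled}, now pointwise. Since $V$ is stationary,
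\[
0=\int_{SM}(\nabla_v\omega_\delta)(v)\,dV\geq-\int_{SM} f\,dV-\delta\,V(SM).
\]
We conclude by letting $\delta\to0$.
\end{proof}

\section{Second Variation of Length}\label{second}

Fix a weakly open set $\mathscr O$ of varifolds containing a stationary one, and three disjoint cores $C_1,C_2,C_3\subset\D$.

\begin{defi}
A pair $(P,w)$ is \emph{admissible} if $P$ is finite, $C_1\cup C_2\cup C_3\subset P\subset\D$, and $w$ is a positive stress on $P$ with $V_w\in\mathscr O$. Its \emph{nullity} is $\dim\ker Q_w$.
\end{defi}

Admissible pairs exist. Indeed, we can take a stress from Theorem \ref{weighted}, enlarge its set of vertices, and add a small positive stress.

\begin{defi}
An \emph{attachment} to $P$ is a pair $(N,s)$, where $N\subset\D\setminus P$ is finite and $s$ is a stress on $P\cup N$ such that $s\geq 0$ on the edges meeting $N$, and $Q_s$ is positive definite on $T_N$. It defines a quadratic form on $T_P$:
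\[
q_s(X)=\min_{Z\in T_N}Q_s(X\oplus Z).
\]
\end{defi}

For each $y\in\D\setminus P$, property (a) gives positive weights on all the edges from $y$ to $P$ which are balanced at $y$. By Proposition \ref{core}, they can be completed to a stress $s_y$. The edges at $y$ are not all parallel, so $(\{y\},s_y)$ is an attachment. We call it a \emph{star} at $y$.

\begin{lemma}\label{attach}
Let $(P,w)$ be admissible and let $(N,s)$ be an attachment. There is an admissible pair $(P\cup N,w')$ whose nullity is at most that of $(P,w)$. The inequality is strict if $q_s$ does not vanish identically on $\ker Q_w$.
\end{lemma}
\begin{proof}
For small $\varepsilon>0$, the stress $w+\varepsilon s$ is non-negative and its varifold lies in $\mathscr O$. Eliminating the variables of $T_N$, we see that its Hessian has the same nullity as the form $Q_w+\varepsilon q_s$ on $T_P$. We then eliminate the variables orthogonal to $\ker Q_w$. What remains is a form $\varepsilon q_s|_{\ker Q_w}+O(\varepsilon^2)$, whose rank is at least that of $q_s|_{\ker Q_w}$. Finally we add a much smaller positive stress on $P\cup N$, which cannot increase the nullity.
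\end{proof}

\begin{theorem}\label{nondeg}
If $(P,w)$ has the least nullity among admissible pairs, then $\ker Q_w=\Kill$.
\end{theorem}
\begin{proof}
Fix $X\in\ker Q_w$. By Lemma \ref{attach}, $q_s(X)=0$ for every attachment $(N,s)$.

\textbf{Step 1}: extension of $X$.

For $y\in\D\setminus P$, choose a star $s_y$, and let $Y(y)$ be the unique minimiser of $Z\mapsto Q_{s_y}(X\oplus Z)$. Let $(N,s)$ be any attachment. Then $s+\sum_{y\in N}s_y$ is an attachment too. The functions $Q_s(X\oplus\cdot)$ and $Q_{s_y}(X\oplus\cdot)$ all have minimum zero, and so does their sum. They therefore have a common minimiser, which must be $Y|_N$. By \eqref{Q},
\begin{equation}\label{EL}
\sum_zs_{yz}\,\dot u(y,z)=0\qquad\text{for all }y\in N,
\end{equation}
where the points of $P$ move with velocity $X$, and those of $N$ with velocity $Y$.

Given $y_0\in M$, choose points $x_i\in P$ satisfying (a) at $y_0$. Near $y_0$ there are smooth positive functions $c_i$ with $\sum c_i(y)u(y,x_i)=0$. For $y\in\D\setminus P$, these weights define an attachment, and \eqref{EL} reads
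\[
\Big(\sum_ic_i(y)h_{yx_i}\Big)Y(y)=-\sum_ic_i(y)B_{yx_i}X(x_i).
\]
Hence $Y$ extends to a smooth vector field on $M$.

\textbf{Step 2}: the angles are preserved.

Fix $y\in\D\setminus P$. Consider a linear relation $\sum c_xu(y,x)=0$ among the edges from $y$ to $P$. We can add a small multiple of it to the weights of the star $s_y$, and complete the result to an attachment. By \eqref{EL}, $\sum c_x\dot u(y,x)=0$. So there is a linear map $L_y$ of $T_yM$ such that
\begin{equation}\label{L}
\dot u(y,z)=L_y\,u(y,z)
\end{equation}
for all $z\in P$ with $d(y,z)<r$.

Now let $z\in\D\setminus P$ with $0<d(y,z)<r$. Give the weight $1$ to the edge $yz$, and balance it at $y$ and at $z$ by non-negative weights on edges going to $P$. Complete these weights to a stress, and add a large multiple of $s_y+s_z$. We get an attachment with $N=\{y,z\}$. Equation \eqref{EL} at $y$ and the balancing condition at $y$ show that \eqref{L} holds for this $z$. By continuity, \eqref{L} holds for every $z$ with $0<d(y,z)<r$, when $z$ moves with velocity $Y(z)$. As $\dot u\perp u$, the map $L_y$ is antisymmetric.

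\textbf{Step 3}: $Y$ is a Killing field.

Let $\gamma$ be the geodesic issuing from $y$ with unit velocity $v$. By \eqref{udot} and \eqref{L}, the normal component $Y^\perp$ along $\gamma|_{[0,r)}$ is the Jacobi field with initial value $Y(y)^\perp$ and initial derivative $L_yv$. In particular,
\begin{equation}\label{two}
(\nabla_vY)^\perp=L_yv,\qquad\big(\nabla^2_{v,v}Y+R(Y,v)v\big)^\perp=0 .
\end{equation}
By the first identity, every vector is an eigenvector of $\nabla Y-L_y$, so this map is a multiple of the identity. As $\D\setminus P$ is dense, $\mathcal L_Yg=2\psi g$ for a smooth function $\psi$. For such a conformal field,
\[
\nabla^2_{v,v}Y+R(Y,v)v=(\mathcal L_Y\nabla)(v,v)=2\,d\psi(v)\,v-\nabla\psi .
\]
By the second identity in \eqref{two}, $\nabla\psi$ is parallel to every $v$. So $\psi$ is constant. Since $\int_M\mathrm{div}\,Y=0$, we get $\psi=0$. Thus $Y\in\Kill$ and $L_y=\nabla Y(y)$.

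Finally, let $x\in P$, and let $y\in\D\setminus P$ with $d(x,y)<r$. Identity \eqref{L} holds when $x$ moves with velocity $X(x)$. It also holds when $x$ moves with velocity $Y(x)$, as $Y$ is a Killing field. By \eqref{udot}, $X(x)-Y(x)\in\ker B_{yx}=\R u(x,y)$. Varying $y$, we conclude that $X=Y|_P$.
\end{proof}

A \emph{pairing} of $P$ is an involution $a\mapsto a'$ such that $aa'\in E(P)$ for all $a$. For a positive stress the matrices $A_a$ are positive definite, and we set
\begin{equation}\label{alphabeta}
\alpha_a=A_a^{-1}u(a,a'),\qquad\beta_a=A_a^{-1}B_{aa'}\alpha_{a'} .
\end{equation}

\begin{prop}\label{generic}
There is an admissible pair $(P,w)$ with $\ker Q_w=\Kill$, and a pairing of $P$, such that
\begin{equation}\label{transverse}
\alpha_a\notin\R u(a,b)\quad\text{and}\quad\beta_a\notin\R u(a,b)\qquad\text{for every edge }ab\text{ and either endpoint }a.
\end{equation}
\end{prop}
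\begin{proof}
Start with a pair of least nullity. Near each of its vertices choose a new point of $\D$, and attach the sum of the stars at these points. By Lemma \ref{attach}, we obtain a pair $(P,w)$ of least nullity with a pairing. Admissibility and the identity $\ker Q_w=\Kill$ are open conditions in the vector space of stresses on $P$.

Fix $a$. One of the three cores, say $C_i$, contains neither $a$ nor $a'$. By (b), there are weights on the edges from $a$ to $C_i$ which are balanced at $a$ and give any prescribed value to $A_a$. The same holds for $a'$, and these weights can be completed to a stress using $E(C_i)$. So the linear map sending a stress to $(A_a,A_{a'})$ is onto.

If $z\neq0$, the vector $A^{-1}z$ describes an open half-space as $A$ ranges over positive definite matrices. We can thus choose $A_{a'}$ with $\alpha_{a'}\notin\ker B_{aa'}$, and then $A_a$ so that any given condition in \eqref{transverse} holds. Each of these conditions says that a vector-valued rational function of the stress is non-zero. They therefore hold simultaneously on a dense set of stresses.
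\end{proof}

\section{Removal of the Multiplicities}\label{removal}

\begin{theorem}\label{multone}
Let $P\subset\D$ be a core with a pairing. Let $w$ be a stress on $P$ such that $0<w_e<1$ for all $e$, $\ker Q_w=\Kill$, and \eqref{transverse} holds. For every large integer $k$ there is a connected geodesic net $\Gamma_k$, containing no closed geodesic, such that $k^{-4}|\Gamma_k|\rightharpoonup V_w$.
\end{theorem}

Throughout the proof $m=k^2$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $k\to\infty$ and are uniform in all indices, and the constants $c$ do not depend on $k$.

\begin{proof}
\textbf{Step 1}: the graph.

For each edge $ab$ choose $S_{ab}=-S_{ba}\subset\Z_k\setminus\{-1,0,1\}$ such that
\begin{equation}\label{fourier}
\max_{j\in\Z_k}\Big|\frac1k\sum_{s\in\Z_k}\big(\mathbf 1_{S_{ab}}(s)-w_{ab}\big)e^{2\pi\sqrt{-1}\,js/k}\Big|=o(1).
\end{equation}
By Hoeffding's inequality, this holds with high probability if each element is selected independently with probability $w_{ab}$. In particular, $|S_{ab}|/k\to w_{ab}$. Choose also signs $\epsilon_a=-\epsilon_{a'}\in\{\pm1\}$.

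The vertices of our graph are the triples $i=(a,p,q)$, with $a\in P$, $p\in\{0,\dots,k-1\}$ and $q\in\Z_k$. The $m$ vertices with a given $a$ form a \emph{cluster}, and the $k$ vertices with given $(a,q)$ form a \emph{row}. We write $[t]\in\{0,\dots,k-1\}$ for the residue of $t$ modulo $k$. We join $(a,p,q)$ to $(b,\tilde p,\tilde q)$ in the following three cases:
\begin{itemize}
\item[(I)] $ab\in E(P)$ and $\tilde q-q\in S_{ab}$;
\item[(II)] $b=a'$, $\tilde q=q+\epsilon_a$ and $p+\tilde p\geq k$;
\item[(III)] $b=a'$, $\tilde q=q$ and $\tilde p=[q-p]$.
\end{itemize}
These relations are symmetric and mutually exclusive. The vertex $(a,p,q)$ has $p$ neighbours of type II and one of type III.

The vertices of a row have the same neighbours of type I, so they lie in one component. The edges of types II and III connect all the rows over $a$ and $a'$. As $(P,E(P))$ is connected, so is our graph.

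\textbf{Step 2}: existence of a balanced position.

We place the vertex $i=(a,p,q)$ at $\exp_a\xi_i$, with $\xi_i\in T_aM$ small. Let $f_{ab}(\xi,\zeta)=\partial_\xi\, d(\exp_a\xi,\exp_b\zeta)$. At the origin, $f_{ab}=-u(a,b)$, $\partial_\xi f_{ab}=h_{ab}$ and $\partial_\zeta f_{ab}=B_{ab}$. The balancing equations are $G(\xi)=0$, where
\[
G_i(\xi)=\frac1m\sum_{j\sim i}f_{ab}(\xi_i,\xi_j),
\]
and $b$ denotes the cluster of $j$.

For a family $\eta=(\eta_i)$, we denote by $\hat\eta_{a,q}$ its means over the rows, and by $\bar\eta\in T_P$ its means over the clusters. Both are also regarded as families indexed by $i$. Define
\[
(H\eta)_i=A_a\eta_i+(\mathcal R\eta)_i,\qquad(\mathcal R\eta)_i=\sum_bB_{ab}\,\frac1k\sum_{s\in S_{ab}}\hat\eta_{b,q+s}.
\]
For the supremum norm, $G(0)=o(1)$ and $DG(0)=H+o(1)$. Moreover $DG$ is uniformly Lipschitz on a fixed ball.

Let $\Pi$ be the orthogonal projection of $T_P$ onto $\Kill$. We claim that
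\begin{equation}\label{invert}
\|\eta\|_\infty\leq c\,\|H\eta+\Pi\bar\eta\|_\infty .
\end{equation}
Let $\|\cdot\|_2$ be the $\ell^2$ norm for the uniform probability measure on the vertices. By \eqref{fourier} and Plancherel's identity, $H$ differs by $o(1)$ in this norm from the operator $\eta\mapsto A_a\eta_i+\sum_bw_{ab}B_{ab}\bar\eta_b$. The latter acts as $Q_w$ on families which are constant on clusters, and as $A_a$ on families with $\bar\eta=0$. As $Q_w+\Pi$ is invertible, \eqref{invert} holds for the norm $\|\cdot\|_2$. By the Cauchy--Schwarz inequality, $\|\mathcal R\eta\|_\infty+\|\Pi\bar\eta\|_\infty\leq c\|\eta\|_2$. Solving for $A_a\eta_i$, we obtain \eqref{invert}.

The quantitative inverse function theorem now gives $\xi$ with
\[
G(\xi)+\Pi\bar\xi=0,\qquad\|\xi\|_\infty=o(1).
\]
Let $K=\Pi\bar\xi\in\Kill$, so that $G_i(\xi)=-K(a)$. The total length is invariant under isometries, so pairing $G_i(\xi)$ with $K(\exp_a\xi_i)$ and summing over $i$ gives zero. This reads $(1+o(1))\sum_a|K(a)|^2=0$ if $K\neq0$. Hence $K=0$ and $G(\xi)=0$.

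\textbf{Step 3}: separation within a row.

Let $p<k-1$. The vertex $(a,p+1,q)$ has the same neighbours of types I and II as $(a,p,q)$, together with one more of type II. This neighbour contributes $m^{-1}(-u(a,a')+o(1))$ to the equation. The two terms of type III differ by $o(m^{-1})$. Subtracting the two equations, we find
\[
(A_a+o(1))(\xi_{a,p+1,q}-\xi_{a,p,q})=m^{-1}(u(a,a')+o(1)).
\]
Summing these increments, we get for all $p,\tilde p$
\begin{equation}\label{first}
\xi_{a,p,q}-\xi_{a,\tilde p,q}=\frac{p-\tilde p}{m}\,(\alpha_a+o(1)).
\end{equation}

\textbf{Step 4}: separation between rows.

Let $\tau(a,p,q)=(a,p,q+1)$ and $\eta_i=\xi_{\tau i}-\xi_i$. The shift $\tau$ preserves the edges of types I and II. Therefore $G_{\tau i}(\xi)=G_i(\xi\circ\tau)+\Theta_i$, where, with $t=q-p$,
\[
\Theta_i=\frac1m\Big(f_{aa'}(\xi_{\tau i},\xi_{a',[t+1],q+1})-f_{aa'}(\xi_{\tau i},\xi_{a',[t],q+1})\Big).
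\]
Set $\theta(t)=[t+1]-[t]$, which equals $1-k$ if $t\equiv-1$ and $1$ otherwise. By \eqref{first},
\[
\Theta_i=m^{-2}\,\theta(q-p)\,(B_{aa'}\alpha_{a'}+o(1)).
\]
Along a row we have $\sum\theta=0$ and $\sum|\theta|\leq2k$. So the row means of $|\Theta|$ are $O(m^{-2})$, while $\hat\Theta=o(m^{-2})$.

Let $\rho$ be the largest row mean of $|\eta|$. We expand the identity $G(\xi\circ\tau)-G(\xi)+\Theta=0$ by the mean value formula. Each first derivative of $f_{ab}$ differs by $o(1)$ from its value at the origin. The neighbours of type I form whole rows. Those of types II and III lie in two rows, and contribute $O(k\rho/m)=o(\rho)$. Hence
\begin{equation}\label{difference}
A_a\eta_i+(\mathcal R\hat\eta)_i+\Theta_i=o(|\eta_i|+\rho).
\end{equation}
Taking absolute values and row means gives $\rho\leq c(\|\hat\eta\|_\infty+m^{-2})$. Taking row means directly gives $H\hat\eta=o(\rho+m^{-2})$. As $\bar\eta=0$, \eqref{invert} yields $\|\hat\eta\|_\infty=o(\rho+m^{-2})$. Therefore $\rho=O(m^{-2})$ and $\|\hat\eta\|_\infty=o(m^{-2})$.

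Going back to \eqref{difference}, we find $\eta_i=-m^{-2}(\beta_a+o(1))$ whenever $q-p\not\equiv-1$. Summing these increments,
\begin{equation}\label{secondscale}
\xi_{a,p,q}-\xi_{a,p,\tilde q}=-\frac{[q-p]-[\tilde q-p]}{m^2}\,(\beta_a+o(1)).
\end{equation}
This is $O(k/m^2)=o(1/m)$. By \eqref{first} and \eqref{secondscale}, two distinct vertices of the cluster $a$ have distinct positions. The direction of their difference is within $o(1)$ of the line $\R\alpha_a$ if $p\neq\tilde p$, and of the line $\R\beta_a$ if $p=\tilde p$.

\textbf{Step 5}: conclusion.

Realise each edge of the graph by the minimising segment between its endpoints. We claim that for large $k$, two distinct segments never have the same tangent line at a common point, endpoints included.

Suppose first that they lie over different edges of $E(P)$. If the claim failed along a sequence $k\to\infty$, then in the limit three points of $\D$ would lie on a geodesic segment of length at most $2r$. This is excluded.

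Suppose next that they lie over the same edge $ab$. They have different endpoints in one of the two clusters, say $a$. If they were tangent at a common point, both would lie on one minimising geodesic. The difference of these two endpoints would then have direction $\pm u(a,b)+o(1)$. This contradicts Step 4 and \eqref{transverse}, and the claim is proved.

Let $\Gamma_k$ be the union of the segments. Any two of them meet in at most one point, and we subdivide them at these points. Each subdivision adds two opposite unit vectors, so $\Gamma_k$ is a connected geodesic net of multiplicity one. By the claim, a geodesic contained in $\Gamma_k$ cannot pass from one of the original segments to another. In particular, $\Gamma_k$ contains no closed geodesic.

Finally, there are $(w_{ab}+o(1))m^2$ segments over $ab$, and they converge uniformly to $ab$. Thus $m^{-2}|\Gamma_k|\rightharpoonup V_w$.
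\end{proof}

\section{Limiting Procedure}\label{limiting}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathscr U$ be a weakly open neighbourhood of $V$ among varifolds of mass one. Let $\mathscr O$ be the set of positive multiples of elements of $\mathscr U$. It is weakly open, as the mass is continuous.

Proposition \ref{generic} gives a pair $(P,w)$ with $V_w\in\mathscr O$. Multiplying $w$ by a small constant, we may assume that $w<1$. This affects neither $\ker Q_w$ nor \eqref{transverse}. The nets of Theorem \ref{multone} then satisfy $\Len(\Gamma_k)\to\infty$, and $|\Gamma_k|/\Len(\Gamma_k)\in\mathscr U$ for large $k$. We conclude by letting $\mathscr U$ run through a countable basis of neighbourhoods of $V$.
\end{proof}

\section{Manifolds of Finite Volume}\label{noncompact}

When $M$ is not compact, the outermost vertices cannot be surrounded by their neighbours. We hold them instead by long geodesics, which come back by recurrence. We call \emph{arc} a geodesic segment whose endpoints are distinct and not conjugate along it. Its length is a smooth function of the endpoints under small displacements, so arcs can be used as additional edges.

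\begin{proof}[Proof of Theorem \ref{finitevol}]
The Liouville measure is finite and invariant under the geodesic flow.

\textbf{Step 1}: choice of a domain.

Consider the vector fields $Y$ on a metric ball such that $\mathcal L_Yg$ is a constant multiple of $g$. They form a finite-dimensional space, and restriction to a smaller concentric ball is injective. So the dimension is constant for large radii, and every such field on a large ball $\Omega$ extends to $M$. Along unit speed geodesics, $\scal{Y}{\gamma'}$ is then affine with a fixed slope, which is zero by Poincaré recurrence. Hence $Y\in\Kill$.

Fix such a ball $\Omega$. Choose $r<1$ as before for the unit neighbourhood of $\Omega$, and a countable dense set $\D\subset\Omega$.

By recurrence, almost every geodesic which meets $\Omega$ returns to it in both time directions. By Fubini's theorem, almost every point $x$ with $d(x,\Omega)<r$ is therefore the origin of $2n$ arcs ending in $\Omega$, with initial directions $\pm v_1,\dots,\pm v_n$ for some basis $(v_i)$. Choose a finite set $C$ of such points satisfying (a) at every $y\in\overline\Omega$. Estimate \eqref{apriori} then holds for $C\subset P\subset C\cup\Omega$.

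\textbf{Step 2}: construction of a core.

Let the finite sets $P_j\supset C$ exhaust $C\cup\D$. We take as edges the short ones, together with the arcs between points of $P_j$ of length at most $j$ for which the Jacobian of the exponential map has absolute value at least $1/j$. They are finite in number. We claim that for some $j$, every $X\in T_{P_j}$ with $d\ell_e(X)\geq0$ for all edges is in $\Kill$.

Otherwise, we normalise $X_j$ as in Proposition \ref{core}, and take a weak limit $X$ of $\widetilde X_j$ on $\Omega$. Every arc with endpoints in $\Omega$ is a limit of edges. So, as in Lemma \ref{weak}, the function $a(v)=\scal Xv$ satisfies $a(\varphi_tv)\geq a(v)$ for almost all $(v,t)$ such that $t>0$ and both base points are in $\Omega$. Thus $a$ is essentially non-decreasing along almost every orbit, on the set of times spent over $\Omega$.

By Birkhoff's ergodic theorem, almost every orbit which spends positive time in a set $\{a<\lambda\}$, $\lambda\in\mathbb Q$, does so again arbitrarily late. Hence $a$ is essentially constant along almost every orbit. So $X$ is a Killing field on $\Omega$, and it is the restriction of some $K\in\Kill$.

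Set $Z_j=X_j-K$. For $x\in C$, we integrate the inequality $d\ell_e(Z_j)\geq0$ over the arcs from $x$ close to one of the $2n$ arcs of Step 1. As in Proposition \ref{core}, every limit point $\zeta$ of $Z_j(x)$ satisfies $\scal\zeta{\pm v_i}\leq0$, so $\zeta=0$. By \eqref{apriori}, $\max_{P_j}|Z_j|\to0$, which is a contradiction.

We fix this $j$ and its arcs. By \eqref{apriori}, the property just proved persists when we add points of $\D$ with their short edges. Statements 2) and 3) of Proposition \ref{core} follow as before.

\textbf{Step 3}: integer multiplicities.

Let $y_0\in\D$. Among the positive stresses on finite sets $P$ with $P_j\cup\{y_0\}\subset P\subset C\cup\D$, choose one of least nullity. Lemma \ref{attach} and the proof of Theorem \ref{nondeg} apply, as the attachments are made at points of $\D\subset\Omega$ by short edges. They give a field $Y$ on $\Omega$ with $\mathcal L_Yg=2\psi g$ and $\psi$ constant, which extends to a Killing field by Step 1. Every vertex is at distance less than $r$ from $\Omega$, so the end of that proof gives $\ker Q_w=\Kill$.

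For rational weights $w'$ close to $w$, the implicit function theorem solves the equation $\nabla(\sum w'_e\ell_e)(\xi)+\Pi\xi=0$, in normal coordinates around the vertices. As in Step 2 of Theorem \ref{multone}, $\Pi\xi=0$. We clear the denominators, subdivide the edges where they meet, and add the weights where they overlap. This gives a geodesic net with multiplicities which passes as close to $y_0$ as we wish. Since $y_0\in\D$ is arbitrary and $\Omega$ is arbitrarily large, the theorem follows.
\end{proof}

\section{A Counter-example for Closed Geodesics}\label{counter}

Nets cannot be replaced by closed geodesics in Theorem \ref{main}, even when $V$ is the Liouville measure. The following phenomenon is classical (see Weinstein \cite{Wei}).

\begin{prop}
There is a smooth metric on $S^2$ for which the Liouville measure is not a weak limit of positive combinations of varifolds of closed geodesics.
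\end{prop}
\begin{proof}
Take a metric of revolution equal to $ds^2+\lambda^2\cos^2\!s\,d\vartheta^2$ for $|s|<\delta$, with $\lambda$ irrational. This band is locally isometric to an equatorial band of the round sphere, with longitude $\lambda\vartheta$. A geodesic crossing the equator at an angle in $(0,\delta)$ stays in the band and develops onto a great circle. During each oscillation, $\vartheta$ changes by $\pm2\pi/\lambda$, so the geodesic never closes. The unit vectors tangent to these geodesics form a non-empty open set. It has positive Liouville measure, and no closed geodesic meets it.
\end{proof}

\begin{thebibliography}{BMMS}

\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, The structure of stationary one dimensional varifolds with positive density, \emph{Invent. Math.} 34 (1976).

\bibitem[Alm]{Alm} F. J. Almgren, \emph{The theory of varifolds}, mimeographed notes, Princeton, 1965.

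\bibitem[Ban]{Ban} V. Bangert, Closed geodesics on complete surfaces, \emph{Math. Ann.} 251 (1980).

\bibitem[Bir]{Bir} G. D. Birkhoff, Dynamical systems with two degrees of freedom, \emph{Trans. Amer. Math. Soc.} 18 (1917).

\bibitem[BMMS]{BMMS} G. Bouchitté, O. Mattei, G. W. Milton and P. Seppecher, On the forces that cable webs under tension can support and how to design cable webs to channel stresses, \emph{Proc. R. Soc. A} 475 (2019).

\bibitem[CLNR]{CLNR} G. R. Chambers, Y. Liokumovich, A. Nabutovsky and R. Rotman, Geodesic nets on non-compact Riemannian manifolds, \emph{J. Reine Angew. Math.} 799 (2023).

\bibitem[CDZ]{CDZ} Z. Chen, S. Deng and H. Zhang, Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces, arXiv:2610.21054.

\bibitem[GW]{GW} R. E. Greene and H. Wu, On the subharmonicity and plurisubharmonicity of geodesically convex functions, \emph{Indiana Univ. Math. J.} 22 (1973).

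\bibitem[HM]{HM} J. Hass and F. Morgan, Geodesic nets on the 2-sphere, \emph{Proc. Amer. Math. Soc.} 124 (1996).

\bibitem[Iri]{Iri} K. Irie, Dense existence of periodic Reeb orbits and ECH spectral invariants, \emph{J. Mod. Dyn.} 9 (2015).

\bibitem[IMN]{IMN} K. Irie, F. C. Marques and A. Neves, Density of minimal hypersurfaces for generic metrics, \emph{Ann. of Math.} 187 (2018).

\bibitem[LiS]{LiS} X. Li and B. Staffa, On the equidistribution of closed geodesics and geodesic nets, \emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem[LS]{LS} Y. Liokumovich and B. Staffa, Generic density of geodesic nets, arXiv:2107.12340.

\bibitem[LF]{LF} L. A. Lyusternik and A. I. Fet, Variational problems on closed manifolds, \emph{Dokl. Akad. Nauk SSSR} 81 (1951).

\bibitem[MNS]{MNS} F. C. Marques, A. Neves and A. Song, Equidistribution of minimal hypersurfaces for generic metrics, \emph{Invent. Math.} 216 (2019).

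\bibitem[MR]{MR} A. Michelat and T. Rivière, A viscosity method for the min-max construction of closed geodesics, \emph{ESAIM Control Optim. Calc. Var.} 22 (2016).

\bibitem[NP]{NP} A. Nabutovsky and F. Parsch, Geodesic nets: some examples and open problems, \emph{Exp. Math.} 32 (2023).

\bibitem[OAI]{OAI} OpenAI, Infinitely many closed geodesic images on every Riemannian sphere, preprint, github.com/openai/math, 2026.

\bibitem[Pit]{Pit} J. T. Pitts, Regularity and singularity of one dimensional stationary integral varifolds on manifolds arising from variational methods in the large, \emph{Symposia Mathematica} XIV (1974).

\bibitem[RW]{RW} B. Roth and W. Whiteley, Tensegrity frameworks, \emph{Trans. Amer. Math. Soc.} 265 (1981).

\bibitem[Son]{Song} A. Song, Existence of infinitely many minimal hypersurfaces in closed manifolds, \emph{Ann. of Math.} 197 (2023).

\bibitem[Sta]{Sta} B. Staffa, Weyl law for 1-cycles, arXiv:2410.23192.

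\bibitem[Tal]{Tal} T. Talipov, Generic density of stationary geodesic nets that are not closed geodesics, preprint, 2025.

\bibitem[Wei]{Wei} A. Weinstein, Sur la non-densité des géodésiques fermées, \emph{C. R. Acad. Sci. Paris} 271 (1970).

\end{thebibliography}

\end{document}
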